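\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sX}{\mathscr{X}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\K}{\operatorname{K}}
\newcommand{\KK}{\operatorname{KK}}
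\newcommand{\Exts}{\operatorname{Ext}_{\operatorname{s}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ind}{\operatorname{ind}}

\title{On the homotopy groups of the spaces of homomorphisms into $\JS$-stable $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute, at every base point, the homotopy groups of the space of unital
$*$-homomorphisms from a separable unital $C^*$-algebra into a separable unital
$\JS$-stable $C^*$-algebra. They are strong extension groups attached to the path
component, and in particular they satisfy Bott periodicity. Nuclearity, simplicity,
pure infiniteness and the UCT are not assumed. For full homomorphisms with nuclear
domain or codomain, we obtain the formula which Dadarlat proved for Kirchberg algebras,
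together with a classification up to homotopy by $\KK$-theory alone.
As a consequence, Bott periodicity is realized by a homotopy equivalence between
$C_0(\R)\otimes\JS$ and $C_0(\R^3)\otimes\JS$.
\end{abstract}

\section{Introduction}

The link between homotopy groups of spaces of $*$-homomorphisms and extension groups
goes back to J. Cuntz \cite{Cu}, who treated the endomorphisms of stabilized
Cuntz--Krieger algebras. For unital $C^*$-algebras $\A,\B$, let $\Hom(\A,\B)$ be the
space of unital $*$-homomorphisms with the point-norm topology, and let $C_\A$ be
the mapping cone of $\bbC\to\A$. M. Dadarlat \cite{Da} proved that
\begin{equation}\label{eq:Dad}
\pi_n(\Aut(\A))\cong\pi_n(\Hom(\A,\A),\id)\cong\KK^{n+1}(C_\A,\A),\qquad n\ge1,
\end{equation}
for every unital Kirchberg algebra $\A$. The groups
$\Exts^n(\A,\B):=\KK^{n+1}(C_\A,\B)$ are the strong extension groups.
Matsumoto--Sogabe \cite{MS} evaluated \eqref{eq:Dad} for simple Cuntz--Krieger algebras
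and, using the reciprocality of \cite{So}, deduced that $\pi_1$ and $\pi_2$ determine
the algebra. The higher groups add nothing, because \eqref{eq:Dad} is periodic in $n$.
A version for compact group actions was recently given by Kamikawa \cite{Kam}.

These results depend on the classification of purely infinite algebras
(see \cite{Ph}, \cite{Ga}). Without pure infiniteness, periodic answers have been found
in special situations. Jiang \cite{Ji} computed the homotopy groups of the unitary group
$\Hom(C(\T),\B)$ when $\B$ absorbs the Jiang--Su algebra $\JS$.
The automorphism groups of AF algebras were treated by Nistor \cite{Ni}, and those of
strongly self-absorbing algebras by Dadarlat--Winter \cite{DW} and Dadarlat--Pennig
\cite{DP}. Lin \cite{Li} studied approximate homotopy of homomorphisms from $C(X)$
into simple algebras of tracial rank zero. The embeddings of nuclear UCT algebras
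into finite simple nuclear $\JS$-stable algebras are classified in \cite{CGSTW}, but up to
approximate unitary equivalence, which neither implies nor follows from homotopy.
On the other hand, periodicity fails in general, even after stabilization.
By Segal \cite{Se} and Dadarlat--N\'emethi \cite{DN}, the homomorphisms from $C_0(X)$
to $C_0(Y)\otimes\bbK$ are governed by connective $\K$-theory.

In the present paper, we show that $\JS$-stability of the codomain is enough for a
formula of the type \eqref{eq:Dad}. For $\theta\in\Hom(\A,\B)$, let $\theta^\infty$ be
its infinite repeat in the multiplier algebra $M(\B\otimes\bbK)$, and put
\begin{gather*}
\D(\theta)=\{x\in M(\B\otimes\bbK)\mid [x,\theta^\infty(\A)]\subset\B\otimes\bbK\},\\
\Exts^n(\theta)=\K_{n+1}(\D(\theta)).
\end{gather*}
If $\theta$ is weakly contained in $\theta'$, written $\theta\prec\theta'$
(Definition \ref{def:wc}), there is a canonical map
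$\Exts^n(\theta)\to\Exts^n(\theta')$. Our main result is the following.

\begin{theorem}[{Theorem \ref{thm:main}}]\label{thm:A}
Let $\A,\B$ be separable unital $C^*$-algebras with $\B\cong\B\otimes\JS$.
Let $\varphi\in\Hom(\A,\B)$, and let $\sC$ be its path component.
Then $\sC$ is directed by $\prec$, and
\[
\pi_n(\Hom(\A,\B),\varphi)\cong\varinjlim_{\theta\in\sC}\Exts^n(\theta),\qquad n\ge1 .
\]
In particular, the fundamental group is abelian, and
\[
\pi_n(\Hom(\A,\B),\varphi)\cong\pi_{n+2}(\Hom(\A,\B),\varphi),\qquad n\ge1 .
\]
\end{theorem}

There is no condition on $\varphi$, and $\A$ may be, for instance, the full
$C^*$-algebra of any countable group. The periodicity also holds for non unital
algebras and maps (Corollary \ref{cor:periodic}).

Recall that $\varphi$ is full if $\varphi(a)$ generates $\B$ as an ideal for every
$a\ne0$. This is automatic if $\A$ is simple. A pair $\psi,\varphi\in\Hom(\A,\B)$
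has a difference class $\langle\psi,\varphi\rangle\in\Exts^0(\A,\B)$, recalled in
Section \ref{sec:KK}.

\begin{theorem}[{Theorem \ref{thm:full}}]\label{thm:B}
Let $\A,\B$ be as above, and assume that one of them is nuclear.
Let $\varphi,\psi\in\Hom(\A,\B)$ be full.
\begin{enumerate}
\item $\pi_n(\Hom(\A,\B),\varphi)\cong\Exts^n(\A,\B)$ for $n\ge1$.
\item $\varphi$ and $\psi$ are homotopic if and only if $\langle\psi,\varphi\rangle=0$.
\item $\psi$ is homotopic to a unitary conjugate of $\varphi$ if and only if
$\varphi$ and $\psi$ have the same class in $\KK(\A,\B)$.
\end{enumerate}
\end{theorem}

For $\mathcal{O}_\infty$-stable $\B$, statements of this kind follow from the
Kirchberg--Phillips theory. In Theorem \ref{thm:B}, the algebra $\B$ may be finite,
and the two maps may act differently on traces. Among the consequences is that the algebras
$C_0(X\setminus\{x_0\})\otimes\JS$, for connected finite CW complexes $X$, are
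classified up to homotopy equivalence by the groups $\K^*(X)$
(Corollary \ref{cor:spaces}). We do not determine in general which $\KK$-classes
are represented by homomorphisms.

The proof uses no classification theorem and no traces. It compares $\Hom(\A,\B)$ with
a space of compact perturbations of $\theta^\infty$. The homotopy groups of that space
are computed in Section 3 by the methods of Kasparov \cite{Kas}, Dadarlat--Eilers
\cite{DE1} and Thomsen \cite{Th}. For $\KK$-groups defined by a weak containment
condition and their Paschke duality, see also Szab\'o \cite{Sz}.
The new step is in Section 4, where a path of compact perturbations is deformed into
a path of homomorphisms into $\B\otimes\JS$. The stable uniqueness argument
(cf. \cite{Da95}, \cite{DE2}) converts one copy of a homomorphism $\alpha$ into another
homomorphism $\beta$, up to a small error, in the presence of many spare copies.
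We convert the summands of $\alpha\otimes1_m$ one after another, so that the errors
occur at different times and do not add up. Each error is a short path of compact
perturbations, and the same procedure applies to it. The iteration converges over a UHF
algebra. We then pass to $\JS$ through a dimension drop algebra, as Jiang did for
unitaries. The main theorems are proved in Section 5, and Section 6 contains examples.

\section{Preliminary}

Unless otherwise stated, $\A$ and $\B$ are separable unital $C^*$-algebras.
We assume that $\B$ is $\JS$-stable only where we say so.

\subsection{Weak containment}
A representation over $\B$ is a unital $*$-homomorphism $\xi:\A\to\bbL(F)$,
where $F$ is a countably generated Hilbert $\B$-module. The elements of $\Hom(\A,\B)$
are the representations on $F=\B$. We write $\xi^\infty$ for the infinite repeat
of $\xi$ on $F^\infty=\ell^2\otimes F$. For representations on the same module,
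$\xi\equiv\xi'$ means that $\xi(a)-\xi'(a)$ is compact for all $a$.
Fix a compact self-adjoint subset $\Sigma$ of the unit ball of $\A$ with dense linear
span. Then
\[
d(\xi,\xi')=\max_{a\in\Sigma}\|\xi(a)-\xi'(a)\|
\]
is a complete metric for the point-norm topology.
An adjointable operator $V$ is an \emph{essential intertwiner} from $\xi$ to $\rho$ if
$V\xi(a)-\rho(a)V$ is compact for all $a$. Its \emph{defect} is
$\max_{a\in\Sigma}\|V\xi(a)-\rho(a)V\|$. In this case $V^*$ is an essential
intertwiner from $\rho$ to $\xi$ with the same defect.

\begin{definition}\label{def:wc}
We write $\xi\prec\rho$ if there are isometric essential intertwiners from $\xi$ to
$\rho^\infty$ of arbitrarily small defect. We say that $\xi$ and $\rho$ are
\emph{weakly equivalent} if $\xi\prec\rho$ and $\rho\prec\xi$.
A subset $\sX\subset\Hom(\A,\B)$ is \emph{saturated} if it contains every
$\alpha\in\Hom(\A,\B)$ such that $\alpha\prec\bigoplus_k\alpha_k$ for some sequence
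$\alpha_k\in\sX$.
\end{definition}

A continuous family of representations indexed by a compact metrizable space $X$ is
regarded as a representation over $C(X,\B)$. A constant family is denoted by the same
symbol as its value.

\begin{lemma}\label{lem:wc}
\begin{enumerate}
\item If $\xi_k\prec\rho$ for all $k\ge1$, then $\bigoplus_k\xi_k\prec\rho$.
The relation $\prec$ is transitive, and it is preserved by change of coefficients
along a unital $*$-homomorphism $\B\to\B'$.
\item If $\xi_k\prec\rho$, $\xi_k\equiv\xi$ and $d(\xi_k,\xi)\to0$, then $\xi\prec\rho$.
\item Let $(\xi_x)_{x\in X}$ and $(\rho_x)_{x\in X}$ be continuous families with
$\xi_x\equiv\xi_y$ and $\xi_x\prec\rho_x$ for all $x,y$. Assume that $\rho$ is constant
or that the $\xi_x$ act on $\B$. Then $\xi\prec\rho$ over $C(X,\B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take the direct sum of isometries with defects less than $\delta/k$, and use
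$(\rho^\infty)^\infty\cong\rho^\infty$. The errors are compact because their summands
are compact and tend to zero. In particular $\rho\prec\sigma$ implies
$\rho^\infty\prec\sigma$, so transitivity follows by composing isometries.
A change of coefficients preserves isometries and compact operators, and does not
increase norms.

(ii) An essential intertwiner for $\xi_k$ is one for $\xi$, and its defect changes by
at most $d(\xi_k,\xi)$.

(iii) Under either assumption, an essential intertwiner from $\xi_x$ to
$\rho_x^\infty$ is also one from $\xi_y$ to $\rho_y^\infty$, with errors norm continuous
in $y$. So there are a finite open cover $(O_i)$ of $X$ and isometries $V_i$ of defect
less than $\delta$ on $O_i$. For a subordinate partition of unity $(f_i)$, the column
$(f_i^{1/2}V_i)_i$ is an isometric essential intertwiner of defect at most $\delta$.
\end{proof}

For $\theta\in\Hom(\A,\B)$, we always write $\Theta=\theta^\infty$. It acts on
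$E=\ell^2(\{0,1,2,\dots\})\otimes\B$.

\begin{lemma}[{cf. \cite{DE1}}]\label{lem:absorb}
Let $\xi\prec\theta$ be a representation on $F$. There is a norm continuous path
$U_s:F\oplus E\to E$, $s\ge0$, of unitary essential intertwiners from
$\xi\oplus\Theta$ to $\Theta$ whose defects tend to $0$ as $s\to\infty$.
\end{lemma}
\begin{proof}
Since $\xi^\infty\prec\theta$ and $\Theta^\infty\cong\Theta$, there are isometric
essential intertwiners $V_k$, $k\ge0$, from $\xi^\infty$ to $\Theta$ with mutually
orthogonal ranges and with defects tending to $0$.
Put $V_{k+r}=\sqrt{1-r}\,V_k+\sqrt r\,V_{k+1}$ for $0\le r\le1$.
With the canonical unitary $T:F\oplus F^\infty\to F^\infty$, set
\[
U_s(x\oplus y)=V_sT(x\oplus V_s^*y)+(1-V_sV_s^*)y .
\]
This is a unitary essential intertwiner, and its defect is at most four times that
of $V_s$.
\end{proof}

We call such a path an \emph{absorbing path} for $\xi$.

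\subsection{The Jiang--Su algebra}
The algebra $\JS$ of \cite{JS} is unital, simple and nuclear, and $\bbC\to\JS$ is a
$\KK$-equivalence. We fix a unital embedding $j:C[0,1]\to\JS$.
We use the following results.
\begin{itemize}
\item[(Z1)] Let $\mathcal{D}$ be $\JS$ or a UHF algebra $M_{p^\infty}$.
Then $\mathcal{D}\otimes\mathcal{D}\cong\mathcal{D}$, and every unital endomorphism of
$\mathcal{D}$ is a pointwise limit $\lim_{t\to\infty}\Ad w_t$ for a continuous path
of unitaries with $w_0=1$ (\cite[Theorem 2.2]{DW}).
\item[(Z2)] For $P=M_{2^\infty}$ and $Q=M_{3^\infty}$, the algebra
\[
Z_{P,Q}=\{f\in C([0,1],P\otimes Q)\mid f(0)\in P\otimes1,\ f(1)\in1\otimes Q\}
\]
embeds unitally into $\JS$ (\cite[Proposition 3.3]{RW}).
\item[(Z3)] If $\B$ is $\JS$-stable, every element of $\K_1(\B)$ is the class of a
unitary in $\B$ (\cite{Ji}).
\end{itemize}
Suppose that $\B$ is $\JS$-stable. By (Z1), there are an isomorphism
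$\mu:\B\otimes\JS\to\B$ and a continuous path of unitaries $w_t\in\B$ such that
\begin{equation}\label{eq:mu}
w_0=1,\qquad \iota(b):=\mu(b\otimes1)=\lim_{t\to\infty}w_tbw_t^*,\qquad b\in\B .
\end{equation}
By Lemma \ref{lem:wc} (ii), this path joins each $\alpha\in\Hom(\A,\B)$ to
$\iota\alpha$ through homomorphisms weakly equivalent to $\alpha$.

\begin{lemma}\label{lem:mix}
Let $\B$ be $\JS$-stable, and let $\sC$ be a path component of a saturated set $\sX$.
\begin{enumerate}
\item If $X$ is a connected finite CW complex and $\alpha:X\to\sC$ is continuous, there is
$\theta\in\sC$ with $\alpha_x\prec\theta$ for all $x$.
In particular, $\sC$ is directed by $\prec$.
\item For $n\ge1$, every continuous $\alpha:S^n\to\sC$ is homotopic in $\sC$ to a map
$\alpha'$ such that each value of the homotopy is weakly contained in each
$\alpha'_x$. In particular, the $\alpha'_x$ are mutually weakly equivalent.
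\end{enumerate}
\end{lemma}
\begin{proof}
Regard a path $\gamma:[0,1]\to\sC$ as a homomorphism into $\B\otimes C[0,1]$, and put
$\overline\gamma=\mu\circ(\id\otimes j)\circ\gamma$.
Let $(t_k)$ be dense in $[0,1]$. We claim that
\begin{equation}\label{eq:mix}
\gamma_t\prec\overline\gamma\prec\bigoplus_k\gamma_{t_k},\qquad t\in[0,1].
\end{equation}
By Lemma \ref{lem:wc} (ii) and (iii), $\gamma$ is weakly contained in the constant
family $\bigoplus_k\gamma_{t_k}$. Changing coefficients gives
$\overline\gamma\prec\bigoplus_k\iota\gamma_{t_k}\prec\bigoplus_k\gamma_{t_k}$.
For the first relation, let $h\in C[0,1]$ be a nonzero positive function whose support
lies in $\{s\mid d(\gamma_s,\gamma_t)<\delta\}$. As $\JS$ is simple, there are finitely many
$c_i\in\JS$ with $\sum_ic_i^*j(h)^2c_i=1$. The column $(1\otimes j(h)c_i)_i$ is an
isometry from $\gamma_t\otimes1$ to a multiple of $(\id\otimes j)\gamma$ with defect
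at most $\delta$. Hence $\gamma_t\prec\iota\gamma_t\prec\overline\gamma$.

By \eqref{eq:mix}, we have $\overline\gamma\in\sX$. Apply the construction to the paths
$t\mapsto\gamma_{rt}$, $0\le r\le1$, and use \eqref{eq:mu}. This gives a path in $\sX$
from $\gamma_0$ to $\overline\gamma$. It depends continuously on $\gamma$, and all of
its values are weakly contained in $\bigoplus_k\gamma_{t_k}$.

For (i), let $\gamma$ be the composition of $\alpha$ with a continuous surjection
$[0,1]\to X$, and put $\theta=\overline\gamma$.
For (ii), take a continuous surjection $R:[0,1]\to SO(n+1)$ with $R(0)=1$. Put
$\gamma^x_t=\alpha_{R(t)x}$ and $\alpha'_x=\overline{\gamma^x}$.
All the paths $\gamma^x$ have the same image, so \eqref{eq:mix} gives the assertion.
\end{proof}

\section{The strong extension groups of a homomorphism}

\subsection{The groups $\Exts^n(\theta)$}
The algebra $\D(\theta)\subset\bbL(E)$ consists of the essential intertwiners from
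$\Theta$ to itself, and $\Exts^n(\theta)=\K_{n+1}(\D(\theta))$.
If $\theta\prec\theta'$, there is an isometric essential intertwiner $V$ from $\Theta$
to $\Theta'$. The $*$-homomorphism $x\mapsto VxV^*$ induces a map
\begin{equation}\label{eq:connect}
\K_*(\D(\theta))\longrightarrow\K_*(\D(\theta')).
\end{equation}
It does not depend on $V$, since for another choice $V'$ the partial isometry
$V'V^*$ lies in $\D(\theta')$. So these maps are compatible with composition, and
$\theta'=\theta$ gives the identity. In the same way, we identify $\K_*(\D(\theta))$ with the
$\K$-groups of the essential commutant of any finite or infinite multiple of $\Theta$.
Since such a multiple is unitarily equivalent to $\Theta$, every element of
$\K_1(\D(\theta))$ is the class of a unitary in $\D(\theta)$.

Let $\D_X(\theta)$ be the corresponding algebra for the constant family $\theta$ over $X$.
It consists of the bounded strictly continuous maps $u:X\to\bbL(E)$ such that
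$[u,\Theta(a)]\in C(X,\bbK(E))$ for all $a$.

\begin{proposition}\label{prop:DX}
For a finite CW complex $X$, the inclusion $C(X,\D(\theta))\subset\D_X(\theta)$
induces an isomorphism of $\K$-groups.
\end{proposition}
\begin{proof}
We first show that the two end point evaluations
$\D_{[0,1]}(\theta)\to\D(\theta)$ agree on $\K$-theory. Following Kasparov, we reduce
this to the $\K$-homology of the interval.

Let $u\in\D_{[0,1]}(\theta)$ be a unitary, and put
$c_a=u\Theta(a)u^*-\Theta(a)\in C[0,1]\otimes\bbK(E)$.
For a unital representation $\sigma$ of $C[0,1]$ on a separable Hilbert space $H$,
let $u_\sigma\in\bbL(H\otimes E)$ be the image of $u$ under the strictly continuous
extension of $\sigma\otimes\id$. Then
\[
u_\sigma(1\otimes\Theta(a))u_\sigma^*=1\otimes\Theta(a)+(\sigma\otimes\id)(c_a).
\]
If $\sigma-\sigma'$ takes compact values, it follows that $u_\sigma^*u_{\sigma'}$
essentially commutes with $1\otimes\Theta$.

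Let $\tau$ be the direct sum of the evaluations at the rational points, each with
infinite multiplicity, and put $\sigma_i=\ev_i\oplus\tau$ for $i=0,1$.
There is a unitary $W$ with $\sigma_1=\Ad W\circ\sigma_0$, and it essentially commutes
with $\sigma_0$. The $\K_1$-group of the essential commutant of $\sigma_0$ is a reduced
$\K$-homology group of $[0,1]$, and hence vanishes (\cite[Chapters 5 and 6]{HR}).
After adding copies of $\sigma_0$ to $\tau$, we thus have a norm continuous path of
unitaries $W_t$ from $1$ to $W$ in this essential commutant. Now
\[
u_{\sigma_0}^*u_{\Ad W_t\circ\sigma_0}
=u_{\sigma_0}^*(W_t\otimes1)u_{\sigma_0}(W_t\otimes1)^*
\]
is a norm continuous path from $1$ to $u(0)^*u(1)\oplus1$ in the essential commutant of
$1\otimes\Theta$. Hence $[u(0)]=[u(1)]$. The same argument applies to a unitary in
$C(\T,\D_{[0,1]}(\theta))$, and this proves the assertion for $\K_0$.

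Replacing $\B$ by $C(X,\B)$, we see that $X\mapsto\K_*(\D_X(\theta))$ is a homotopy
functor. So the proposition holds for discs. If $X$ is obtained from $X'$ by attaching
a disc $\Delta$, then $\D_X(\theta)$ is the pullback of $\D_{X'}(\theta)$ and
$\D_\Delta(\theta)$ over $\D_{\partial\Delta}(\theta)$. The restriction
$\D_\Delta(\theta)\to\D_{\partial\Delta}(\theta)$ is onto, since $u$ is extended by
$rx\mapsto ru(x)$. The Mayer--Vietoris sequence and the five lemma complete the proof,
by induction on the dimension and the number of cells.
\end{proof}

In particular, for a base point $x_0\in S^n$, we identify
\begin{equation}\label{eq:sphere}
\Exts^n(\theta)=\operatorname{Ker}\bigl(\ev_{x_0}:\K_1(\D_{S^n}(\theta))\to\K_1(\D(\theta))\bigr).
\end{equation}
This identification is compatible with the maps \eqref{eq:connect}.

\subsection{Compact perturbations of $\Theta$}
Let $\xi\equiv\xi'$ be representations weakly contained in $\theta$, with absorbing
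paths $U_s$ and $U'_s$. Then $U_0'U_0^*$ is a unitary in $\D(\theta)$, and we put
\[
[\xi,\xi']_\theta=[U'_0U_0^*]\in\K_1(\D(\theta)).
\]

\begin{lemma}\label{lem:index}
This class does not depend on the absorbing paths, and it is natural under change of
coefficients. Moreover, the following hold.
\begin{enumerate}
\item $[\xi,\xi']_\theta+[\xi',\xi'']_\theta=[\xi,\xi'']_\theta$, and
$[\xi\oplus\rho,\xi'\oplus\rho]_\theta=[\xi,\xi']_\theta$ for $\rho\prec\theta$.
\item $[\Ad u\circ\Theta,\Theta]_\theta=[u]$ for every unitary $u\in\D(\theta)$.
\item The map \eqref{eq:connect} sends $[\xi,\xi']_\theta$ to $[\xi,\xi']_{\theta'}$.
\item If $\xi\equiv\xi'$ are representations over $C([0,1],\B)$ weakly contained in
the constant family $\theta$, then $[\xi_0,\xi'_0]_\theta=[\xi_1,\xi'_1]_\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two absorbing paths for $\xi$ differ by a path of unitaries $u_s\in\D(\theta)$ whose
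defects tend to $0$. We have to show that $[u_0]=0$. Choose $0=s_0<s_1<\cdots$
tending to infinity with $\|u_{s_k}-u_{s_{k+1}}\|\le1$. The unitaries
$u=\bigoplus_{k\ge0}u_{s_k}$ and $u'=\bigoplus_{k\ge0}u_{s_{k+1}}$ essentially commute
with $\Theta^\infty$. As $\|u-u'\|\le1$, we have $[u]=[u']$. As $u=u_0\oplus u'$,
we also have $[u]=[u_0]+[u']$. So $[u_0]=0$. Naturality is now clear.

The first formula of (i) is immediate. For the second, use the absorbing paths
$U_s(1\oplus T_s)$ and $U'_s(1\oplus T_s)$, where $T_s$ is an absorbing path for $\rho$.
For (ii), use the constant paths $T(u^*\oplus1)$ and $T$, where the unitary $T$
intertwines $\Theta\oplus\Theta$ and $\Theta$ exactly.
For (iii), let $T_s$ be an absorbing path from $\Theta\oplus\Theta'$ to $\Theta'$.
Then $T_s(U_s\oplus1)(1\oplus T_s^*)$ is an absorbing path for $\xi$ relative to
$\theta'$, so that $[\xi,\xi']_{\theta'}=[T_0(U'_0U_0^*\oplus1)T_0^*]$.
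Finally, (iv) follows from naturality and Proposition \ref{prop:DX}.
\end{proof}

We define
\[
\sS(\theta)=\{\xi:\A\to\bbL(E)\mid \xi\text{ is a representation},\
\xi\equiv\Theta,\ \xi\prec\theta\}.
\]
By Lemma \ref{lem:wc}, this is a complete metric space, and the corresponding space
over $C(X,\B)$ is $C(X,\sS(\theta))$. For $\alpha\in\Hom(\A,\B)$ with $\alpha\prec\theta$,
we put
\[
\widehat\alpha=\alpha\oplus\theta\oplus\theta\oplus\cdots\in\sS(\theta).
\]
Then $[\widehat\alpha,\Theta]_\theta=[\alpha,\theta]_\theta$.

An isometry $J$ of $\ell^2$ acts on $\sS(\theta)$ by
$\xi\mapsto\Theta+J(\xi-\Theta)J^*$. The isometries of $\ell^2$ form a path connected
space in the strong topology, so this map is homotopic to the identity relative to
$\Theta$. It follows that direct sum, followed by an identification
$\ell^2\oplus\ell^2\cong\ell^2$, makes $\sS(\theta)$ an H-space with unit $\Theta$.

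\begin{proposition}\label{prop:stable}
For a finite CW complex $X$, the map $\xi\mapsto[\xi,\Theta]_\theta$ is a bijection from
the set $[X,\sS(\theta)]$ of free homotopy classes onto $\K_1(\D_X(\theta))$.
It induces group isomorphisms $\pi_n(\sS(\theta),\Theta)\cong\Exts^n(\theta)$ for $n\ge1$.
\end{proposition}
\begin{proof}
For the first assertion, we may replace $\B$ by $C(X,\B)$ and take $X$ to be a point.
The map is well defined and onto by Lemma \ref{lem:index} (iv) and (ii).
Suppose that $[\xi,\xi']_\theta=0$. The unitaries $v_s=U_s'^*U_s$ lie in
$M_2(\D(\theta))$ and satisfy
\[
[v_0]=0,\qquad \lim_{s\to\infty}\Ad v_s\circ(\xi\oplus\Theta)=\xi'\oplus\Theta .
\]
For some $k$, the unitary $v_0\oplus1$ is connected to $1$ in $M_{k+1}(\D(\theta))$.
So $\xi\oplus\Theta^{\oplus k}$ is joined to $\xi'\oplus\Theta^{\oplus k}$ by a path of compact
perturbations weakly contained in $\theta$. After identifying $(\ell^2)^{k+1}$ with
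$\ell^2$, the remark on isometries shows that $\xi$ is joined to $\xi'$ in $\sS(\theta)$.

By \eqref{eq:sphere}, we get a surjection
$\pi_n(\sS(\theta),\Theta)\to\Exts^n(\theta)$. It is additive, by Proposition
\ref{prop:DX} and naturality for the pinch map $S^n\to S^n\vee S^n$. Its kernel is
trivial, since a based map which is freely null-homotopic represents zero in $\pi_n$.
\end{proof}

\subsection{$\Exts^n(\theta)$ as $\KK$-groups}\label{sec:KK}
Recall that $C_\A=\{f\in C_0((0,1],\A)\mid f(1)\in\bbC1\}$ and $S\B=C_0((0,1),\B)$.
A representation $\xi$ on $F$ gives a $*$-homomorphism $\widetilde\xi$ from $C_\A$ to
the adjointable operators on $C_0((0,1),F)$, by $\widetilde\xi(f)(t)=\xi(f(t))$.
If $\xi\equiv\xi'$, then $\widetilde\xi-\widetilde{\xi'}$ takes compact values, because both
$\xi$ and $\xi'$ are unital. This Cuntz pair defines a class
\[
\langle\xi,\xi'\rangle\in\KK(C_\A,S\B)=\Exts^0(\A,\B).
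\]

Assume that $\A$ or $\B$ is nuclear and that $\theta$ is full. We use two known results.
\begin{itemize}
\item[(F1)] For every representation $\xi$ on $E$, there are unitary essential
intertwiners from $\xi\oplus\Theta$ to $\Theta$ of arbitrarily small defect
(\cite[Theorem 2.22]{DE2}). Hence $\alpha\prec\theta$ for all $\alpha\in\Hom(\A,\B)$.
\item[(F2)] Sending a unitary $w$ to the Kasparov module $(\Theta,\Theta,w)$ gives the
Paschke duality isomorphism $\K_1(\D(\theta)/\bbK(E))\cong\KK(\A,\B)$. This is
\cite[Theorem 3.2]{Th} for the absorbing $*$-homomorphism $\Theta\oplus0$.
\end{itemize}

\begin{proposition}\label{prop:KK}
Assume that $\A$ or $\B$ is nuclear and that $\theta$ is full. Then
$\chi([\xi,\Theta]_\theta)=\langle\xi,\Theta\rangle$ defines an isomorphism
$\chi:\K_1(\D(\theta))\to\KK(C_\A,S\B)$.
Moreover, $\Exts^n(\theta)\cong\Exts^n(\A,\B)$ for all $n$.
\end{proposition}
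\begin{proof}
The map $\chi$ is well defined by Proposition \ref{prop:stable}. It sends $[u]$ to the
class of $(\widetilde\Theta,\widetilde\Theta,u)$, so it is additive. Consider the diagram
\[
\begin{CD}
\K_1(\B)@>{i}>>\K_1(\D(\theta))@>>>\K_1(\D(\theta)/\bbK(E))@>>>\K_0(\B)\\
@V{\cong}VV @V{\chi}VV @V{\cong}VV @V{\cong}VV\\
\KK(\bbC,S\B)@>>>\KK(C_\A,S\B)@>>>\KK(\A,\B)@>>>\KK(\bbC,\B).
\end{CD}
\]
The rows are exact, the lower one coming from $0\to S\A\to C_\A\to\bbC\to0$.
The middle and right squares commute up to sign by the definitions.
For the left square, let $v\in1+\bbK(E)$ be a unitary. In the module
$(\widetilde\Theta,\widetilde\Theta,v)$ we may replace $v$ by $T(t)=1+t(v-1)$, because
$(T-v)\widetilde\Theta(f)$ is compact. The representations
$f\mapsto(t\mapsto\Theta(f(t^r)))$, $0\le r\le1$, together with $T$ form a homotopy of
Kasparov modules. At $r=0$ we get the pullback along $C_\A\to\bbC$ of the index of $T$,
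which corresponds to $\pm[v]$. So the left square also commutes up to sign.

A diagram chase shows that $\chi$ is onto. For injectivity it remains to show that $i$
kills the image of the restriction map $\KK(\A,S\B)\to\KK(\bbC,S\B)$.
By (F2) and the right square over $C(\T,\B)$, the image of $\KK(\A,C(\T,\B))$ in
$\K_0(C(\T,\B))$ vanishes in $\K_0(\D_\T(\theta))\cong\K_0(C(\T,\D(\theta)))$.
Taking reduced parts gives the claim.

The last assertion follows by applying the first one over $C(S^n,\B)$ and using
\eqref{eq:sphere}.
\end{proof}

\section{Destabilization of homotopies}

In this section $\B$ and $\theta\in\Hom(\A,\B)$ are arbitrary. We put
\[
\sH(\theta)=\{\widehat\alpha\mid\alpha\prec\theta\},\qquad
\sW(\theta)=\{\widehat\alpha\mid\alpha\text{ is weakly equivalent to }\theta\}.
\]
Then $\sW(\theta)\subset\sH(\theta)$, and $\sH(\theta)$ is closed in $\sS(\theta)$.
For a separable unital nuclear $C^*$-algebra $C$, the map $\xi\mapsto\xi\otimes1$
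is an isometry from $\sS(\theta)$ into $\sS(\theta\otimes1_C)$ which respects these subspaces.

\subsection{Subdivision of paths}
We identify $\sS_m:=\sS(\theta\otimes1_{M_m})$ with the space of representations
$\xi$ on $E^m$ such that $\xi\equiv\Theta^{\oplus m}$ and $\xi\prec\theta$.
Then $\xi\otimes1=\xi^{\oplus m}$. We call the zeroth coordinate of $E$ its \emph{head},
and the sum $\B^m$ of the $m$ heads the head of $E^m$.
The set $\sW_m:=\sW(\theta\otimes1_{M_m})$ consists of the direct sums of a
representation on the head, weakly equivalent to $\theta$, and of copies of $\theta$ on
all the other coordinates.

Let $d^*(\xi,\xi')$ be the infimum of the diameters of the paths in $\sS_m$ from
$\xi$ to $\xi'$, with $\inf\emptyset=\infty$. It satisfies the triangle inequality, and it
does not increase when a common direct summand is added. Both $d$ and $d^*$ are invariant
under conjugation by unitary essential intertwiners between multiples of $\Theta$.
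A unitary $v$ on $E^m$ is \emph{finitely supported} if $v-1$ is a finite matrix over $\B$.

\begin{lemma}\label{lem:inner}
If $\xi_0,\xi_1$ are joined by a path in $\sS(\theta)$ and $\delta>0$, there is a
finitely supported unitary $v$ on $E^2$ such that
\[
d^*(\Ad v\circ(\xi_0\oplus\Theta),\ \xi_1\oplus\Theta)<\delta .
\]
\end{lemma}
\begin{proof}
Put $\kappa=\delta/5$. Choose $0=t_0<\dots<t_r=1$, $r\ge2$, such that the path $\xi_t$
has diameter less than $\kappa$ on each subinterval. Put
$\eta=\xi_{t_1}\oplus\dots\oplus\xi_{t_{r-1}}$. Moving all summands at the same time shows
\[
d^*(\xi_0\oplus\eta,\ \eta\oplus\xi_1)<\kappa .
\]
There is a self-adjoint scalar matrix $h\in M_r$ such that the permutation matrix
$e^{ih}$ conjugates $\xi_1\oplus\eta$ to $\eta\oplus\xi_1$. Let $e_N$ be the projection
of $E$ onto its first $N$ coordinates, and put
\[
y_s=\exp\bigl(ih\otimes(e_N+s(1-e_N))\bigr),\qquad0\le s\le1 .
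\]
These unitaries commute with $\Theta^{\oplus r}$ and agree with $y_1=e^{ih}$ on the range
of $1\otimes e_N$. Since $\xi_1\oplus\eta\equiv\Theta^{\oplus r}$ and $\Sigma$ is compact,
the path $\Ad y_s\circ(\xi_1\oplus\eta)$ has diameter less than $\kappa$ for large $N$.
Thus $y_0\in1+\bbK(E^r)$ satisfies
\[
d^*(\Ad y_0^*\circ(\xi_0\oplus\eta),\ \xi_1\oplus\eta)<2\kappa .
\]
The tail of an absorbing path for $\eta$ provides a unitary essential intertwiner
$U:E^{r-1}\oplus E\to E$ with $d^*(\Ad U\circ(\eta\oplus\Theta),\Theta)<\kappa$.
The unitary $(1\oplus U)(y_0^*\oplus1)(1\oplus U)^*$ lies in $1+\bbK(E^2)$ and satisfies
the required estimate with the bound $4\kappa$. It is joined to a finitely supported
unitary by an arbitrarily short path of unitaries in $1+\bbK(E^2)$.
\end{proof}

The next lemma is the key step. The constant in it does not depend on $m$ or $\delta$.

\begin{lemma}\label{lem:subdivide}
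Let $\varepsilon,\delta>0$, and let $\xi_t$ be a path in $\sS(\theta)$ of diameter at most
$\varepsilon$ with end points in $\sW(\theta)$. For all sufficiently large $m$, the path
$\xi_t^{\oplus m}$ is homotopic in $\sS_m$, relative to its end points, to a finite
concatenation of paths of diameter at most $\delta$ with end points in $\sW_m$.
The image of the homotopy has diameter at most $6\varepsilon$.
\end{lemma}
\begin{proof}
Write $\xi_0=\widehat\alpha$ and $\xi_1=\widehat\beta$, and put
$\kappa=\min\{\delta/11,\varepsilon/9\}$. Choose $0=t_0<\dots<t_r=1$ such that
$\xi_t$ has diameter less than $\kappa$ on each subinterval. By Lemma \ref{lem:inner},
there are finitely supported unitaries $v_k$ on $E^2$ with
\begin{equation}\label{eq:vk}
d^*(\Ad v_k\circ(\xi_0\oplus\Theta),\ \xi_{t_k}\oplus\Theta)<\kappa,\qquad0<k<r .
\end{equation}
All the $v_k-1$ are supported on the head of the first summand together with a finite
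set $\Lambda$ of further coordinates. Since $\theta\prec\alpha$ and $\theta\prec\beta$,
there are $l\ge1$ and isometries $\B^\Lambda\to\B^l$ of defect less than $\kappa$ from
$\theta^{\oplus\Lambda}$ to $\alpha^{\oplus l}$ and to $\beta^{\oplus l}$, respectively.
Here we use that an isometry $\B^\Lambda\to E$ is a norm limit of isometries into
finitely many coordinates. Let $m\ge2l+1$.

The map $[0,1]^m\ni(x_1,\dots,x_m)\mapsto\xi_{x_1}\oplus\dots\oplus\xi_{x_m}$ has an image of
diameter at most $\varepsilon$. Deforming the diagonal of the cube into a path along its
edges, we replace $\xi_t^{\oplus m}$ by the concatenation of the paths
\[
\zeta_t=\widehat\beta^{\,\oplus(i-1)}\oplus\xi_t\oplus\widehat\alpha^{\,\oplus(m-i)},
\qquad i=1,\dots,m .
\]
We fix $i$ and deform $\zeta$ relative to its end points.

In any summand other than the $i$th, the complement of the head carries a copy of
$\Theta$. Use one such copy as the second summand in \eqref{eq:vk}. Then the $v_k$ become
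unitaries on $E^m$, the set $\Lambda$ becomes a set of coordinates outside the head of
$E^m$, and
\begin{equation}\label{eq:vk2}
d^*(\Ad v_k\circ\zeta_0,\ \zeta_{t_k})<\kappa .
\end{equation}
Among the $m-1$ constant summands of $\zeta$, either $l$ are equal to $\widehat\alpha$ or
$l$ are equal to $\widehat\beta$. Let $V$ be the corresponding isometry from $\B^\Lambda$
into the heads of these $l$ summands, regarded as a partial isometry on $E^m$ with $V^2=0$.
Both $\zeta_0$ and $\zeta_1$ act as $\theta^{\oplus\Lambda}$ on $\B^\Lambda$. Hence
$\|[V,\zeta_e(a)]\|<\kappa$ for $a\in\Sigma$ and $e=0,1$. Put
\[
R_s=\exp\Bigl(\frac{\pi s}{2}(V-V^*)\Bigr),\qquad0\le s\le1 .
\]
As $\|[R_s,\zeta_e(a)]\|\le\pi\kappa$, the two paths $s\mapsto\Ad R_s\circ\zeta_e$ have
diameter less than $4\kappa$.

The unitary $R_1$ maps $\B^\Lambda$ into the head of $E^m$ and fixes the $i$th head.
So $v_k'=R_1v_kR_1^*$ acts as the identity outside the head of $E^m$. Therefore
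\[
\omega_k:=\Ad v_k'\circ\zeta_0\in\sW_m .
\]
By \eqref{eq:vk2} and $d^*(\zeta_0,\Ad R_1\circ\zeta_0)<4\kappa$, we have
\begin{equation}\label{eq:vk3}
d^*(\omega_k,\ \Ad R_1\circ\zeta_{t_k})<5\kappa .
\end{equation}

The square $(s,t)\mapsto\Ad R_s\circ\zeta_t$ deforms $\zeta$ into the path which follows
$\Ad R_s\circ\zeta_0$, then $\Ad R_1\circ\zeta_t$, and then $\Ad R_{1-s}\circ\zeta_1$.
At each point $\Ad R_1\circ\zeta_{t_k}$, $0<k<r$, insert a path to $\omega_k$ given by
\eqref{eq:vk3}, followed by its reverse. The points
$\zeta_0,\omega_1,\dots,\omega_{r-1},\zeta_1$ of $\sW_m$ cut the resulting path into pieces
of diameter less than $11\kappa\le\delta$. These deformations stay within distance
$\varepsilon+9\kappa$ of $\zeta_0$, and so within distance $3\varepsilon$ of $\xi_0^{\oplus m}$.
\end{proof}

\subsection{UHF algebras and the Jiang--Su algebra}
\begin{proposition}\label{prop:UHF}
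Let $C=M_{p^\infty}$ for an integer $p\ge2$, and let $\Delta$ be a closed disc of dimension
$1$ or $2$. Suppose that $\xi:\Delta\to\sS(\theta)$ is continuous and maps $\partial\Delta$
into $\sW(\theta)$. Then $\xi\otimes1$ is homotopic in $\sS(\theta\otimes1_C)$, relative
to $\partial\Delta$, to a map into $\sW(\theta\otimes1_C)$.
\end{proposition}
\begin{proof}
Let first $\Delta=[0,1]$. We construct paths $\xi^k$ over $\B\otimes M_{n_k}$, where $n_k$ is
a power of $p$, such that $\xi^k$ is a finite concatenation of paths of diameter at most
$2^{1-k}$ with end points in $\sW_{n_k}$. We start with $\xi^0=\xi$ and $n_0=1$.
Given $\xi^k$, apply Lemma \ref{lem:subdivide} over $\B\otimes M_{n_k}$ to each of its pieces,
with a common power $m$ of $p$, and put $n_{k+1}=n_km$. This gives $\xi^{k+1}$, together
with a homotopy from $\xi^k\otimes1$ to $\xi^{k+1}$ which fixes the end points and moves
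no point by more than $6\cdot2^{1-k}$.

Regard all these paths as paths in the complete metric space $\sS(\theta\otimes1_C)$.
The infinite concatenation of the homotopies converges uniformly. It joins $\xi\otimes1$
to the path $\sigma=\lim_k\xi^k$. Every point of $\sigma$ lies in the closure of
$\sW(\theta\otimes1_C)$, and hence in $\sH(\theta\otimes1_C)$.
Finally, use $C\cong C\otimes M_p$, and deform $\sigma^{\oplus p}$ into the path along the
edges of the cube, as in the proof of Lemma \ref{lem:subdivide}.
At each time, one of the summands is $\sigma_0$ or $\sigma_1$. So this path lies in
$\sW(\theta\otimes1_C)$.

Let now $\Delta$ be two dimensional. Composing with a self-map of $\Delta$ which fixes
$\partial\Delta$, we may assume that $\xi$ maps the center into $\sW(\theta)$.
In polar coordinates, $\xi$ is a path over $C(\T,\B)$. By Lemma \ref{lem:wc} (iii), its
end points belong to the set $\sW$ of the constant family $\theta$.
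The first case applies, and the resulting homotopy descends to $\Delta$.
\end{proof}

\begin{theorem}\label{thm:destab}
Let $\xi_t$ be a path in $\sS(\theta)$ with end points in $\sW(\theta)$.
Then $\xi_t\otimes1$ is homotopic in $\sS(\theta\otimes1_\JS)$, relative to its end points,
to a path $\widehat{\alpha_t}$, where $\alpha_t\in\Hom(\A,\B\otimes\JS)$ and
$\alpha_t\prec\theta\otimes1$.
\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:UHF} with $P=M_{2^\infty}$ and with $Q=M_{3^\infty}$, and put
the two homotopies side by side. We obtain a map
$G:[0,1]^2\to\sS(\theta\otimes1_{P\otimes Q})$ with
\[
G(\tfrac12,t)=\xi_t\otimes1,\qquad G(s,0)=\xi_0\otimes1,\qquad G(s,1)=\xi_1\otimes1 .
\]
Its values lie in $\sS(\theta\otimes1_P)$ for $s\le\frac12$ and in
$\sS(\theta\otimes1_Q)$ for $s\ge\frac12$, and it maps the boundary of the square into $\sW(\theta\otimes1_{P\otimes Q})$.
Apply the two dimensional case of Proposition \ref{prop:UHF} to $G$, with $C$ a second
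copy of $P\otimes Q$, and rename $P\otimes P$ and $Q\otimes Q$ as $P$ and $Q$.
Then $G$ is homotopic, relative to the boundary, to a map $G'$ into
$\sW(\theta\otimes1_{P\otimes Q})$.

The squares $(s,t)\mapsto G(\frac12+r(s-\frac12),t)$, $0\le r\le1$, followed by this
homotopy, deform $(s,t)\mapsto\xi_t\otimes1$ into $G'$. Throughout the deformation,
the edge $s=0$ lies in $\sS(\theta\otimes1_P)$, the edge $s=1$ lies in
$\sS(\theta\otimes1_Q)$, and the other two edges are fixed.
Hence each square is a path, with parameter $t$, of compact perturbations of
$\Theta\otimes1$ over $\B\otimes Z_{P,Q}$. These are weakly contained in
$\theta\otimes1$ by the proof of Lemma \ref{lem:wc} (iii). Indeed, we may take a cover of
$[0,1]$ in which $0$ and $1$ each belong to only one set, and use isometries over
$\B\otimes P$ and $\B\otimes Q$, respectively, on these two sets.
This proves the theorem with $Z_{P,Q}$ in place of $\JS$, and (Z2) finishes the proof.
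\end{proof}

\section{Formulas of $\pi_n(\Hom(\A,\B))$}

\subsection{Main theorem}
Theorem \ref{thm:A} is the case $\sX=\Hom(\A,\B)$ of the following theorem.

\begin{theorem}\label{thm:main}
Let $\A,\B$ be separable unital $C^*$-algebras with $\B\cong\B\otimes\JS$.
Let $\sX\subset\Hom(\A,\B)$ be saturated, and let $\sC$ be the path component of
$\varphi$ in $\sX$.
\begin{enumerate}
\item $\sC$ is directed by $\prec$, and
$\pi_n(\sX,\varphi)\cong\varinjlim_{\theta\in\sC}\Exts^n(\theta)$ for all $n\ge1$.
\item If $\theta\in\sC$ weakly contains every element of $\sC$, then
$\alpha\mapsto\widehat\alpha$ is a weak homotopy equivalence from $\sC$ to the path
component of $\Theta$ in $\sS(\theta)$.
\item Let $\psi$ be weakly equivalent to $\varphi$. Then $\psi$ is homotopic to $\varphi$
through homomorphisms weakly contained in $\varphi$ if and only if
$[\psi,\varphi]_\varphi=0$.
\end{enumerate}
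\end{theorem}
\begin{proof}
We begin with (iii). Necessity follows from Lemma \ref{lem:index} (iv).
If $[\psi,\varphi]_\varphi=0$, then $\widehat\psi$ and $\widehat\varphi$ are joined by a
path in $\sS(\varphi)$ by Proposition \ref{prop:stable}. Theorem \ref{thm:destab}
gives a path of homomorphisms $\alpha_t\prec\varphi\otimes1$ from $\psi\otimes1$ to
$\varphi\otimes1$. Then $\mu\alpha_t\prec\varphi$ joins $\iota\psi$ to $\iota\varphi$,
and \eqref{eq:mu} completes the homotopy.

(i) The set $\sC$ is directed by Lemma \ref{lem:mix} (i).
Fix a pole $x_0\in S^n$. For a continuous map $\alpha:S^n\to\sC$, choose
$\theta\in\sC$ which weakly contains all of its values. By \eqref{eq:sphere}, the class
$[\alpha,\alpha_{x_0}]_\theta$, formed over $C(S^n,\B)$, lies in $\Exts^n(\theta)$.
Let $\ind(\alpha)$ be its image in the inductive limit. It does not depend on $\theta$,
by Lemma \ref{lem:index} (iii). It depends only on the free homotopy class of $\alpha$,
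because all the values of a homotopy are also weakly contained in a single element of $\sC$.
As in Proposition \ref{prop:stable}, $\ind$ is a group homomorphism on $\pi_n(\sC,\varphi)$.

Suppose that $\ind(\alpha)=0$. Then $[\alpha,\alpha_{x_0}]_{\theta}=0$ for some
$\theta\in\sC$. Choose a path in $\sC$ from a value of $\alpha$ to $\theta$. By pulling a
small disc of $S^n$ along this path, we deform $\alpha$ to a map whose image contains
$\theta$ and all the values of the deformation. Apply Lemma \ref{lem:mix} (ii) to
this map, let $\alpha'$ be the result, and put $\theta'=\alpha'_{x_0}$.
Then $\theta'$ weakly contains $\theta$ and the whole homotopy from $\alpha$ to $\alpha'$.
So $[\alpha',\theta']_{\theta'}=0$. By Lemma \ref{lem:wc} (iii), $\alpha'$ is weakly
equivalent to the constant family $\theta'$ over $C(S^n,\B)$.
By (iii) for the codomain $C(S^n,\B)$, the map $\alpha'$ is null-homotopic through
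homomorphisms weakly contained in $\theta'$, and these belong to $\sX$.
Hence $\ind$ is injective.

Let $\theta\in\sC$ and $c\in\Exts^n(\theta)$. By Proposition \ref{prop:stable}, we have
$c=[\xi,\Theta]_\theta$ for a map $\xi:S^n\to\sS(\theta)$ which sends both poles to $\Theta$.
Regard $\xi$ as a path from $\Theta$ to $\Theta$ over $C(S^{n-1},\B)$.
Theorem \ref{thm:destab} gives a map $\beta:S^n\to\Hom(\A,\B\otimes\JS)$, equal to
$\theta\otimes1$ at the poles, such that $\beta\prec\theta\otimes1$ and $\widehat\beta$ is
homotopic to $\xi\otimes1$. The map $\alpha=\mu\beta$ takes values in $\sX$ and satisfies
$\alpha_{x_0}=\iota\theta$, so it takes values in $\sC$.
Writing $\iota_*$ for the change of coefficients along $\iota$, we have
\[
[\alpha,\iota\theta]_\theta=[\iota_*\xi,\iota_*\Theta]_\theta=[\xi,\Theta]_\theta=c .
\]
The first equality follows from Lemma \ref{lem:index} (i) and (iv). For the second,
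change coefficients along the $*$-homomorphism $\B\to C([0,\infty],\B)$ given by
\eqref{eq:mu}. The image of $\theta$ is weakly contained in the constant family $\theta$ by
Lemma \ref{lem:wc} (iii), so Lemma \ref{lem:index} (iv) applies.
Since $\alpha$ is freely homotopic in $\sC$ to a map based at $\varphi$, the homomorphism
$\ind$ is onto.

(ii) In this case the inductive limit is $\Exts^n(\theta)$, and
$\ind(\alpha)=[\widehat\alpha,\Theta]_\theta$. So the assertion follows from (i) and
Proposition \ref{prop:stable}.
\end{proof}

\begin{corollary}\label{cor:periodic}
Let $\A,\B$ be separable $C^*$-algebras, not necessarily unital, with
$\B\cong\B\otimes\JS$. At every base point, the space of all $*$-homomorphisms from $\A$ to $\B$
has an abelian fundamental group and satisfies $\pi_n\cong\pi_{n+2}$ for $n\ge1$.
\end{corollary}
\begin{proof}
Let $\A^+,\B^+$ be obtained by adjoining new units. The space is homeomorphic to
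$\{\alpha\in\Hom(\A^+,\B^+\otimes\JS)\mid\alpha(\A)\subset\B\otimes\JS\}$, which is saturated.
The connecting maps \eqref{eq:connect} are induced by $*$-homomorphisms, so they commute
with the Bott isomorphisms $\Exts^n(\theta)\cong\Exts^{n+2}(\theta)$.
\end{proof}

\subsection{Full homomorphisms}
\begin{theorem}\label{thm:full}
Let $\A,\B$ be separable unital $C^*$-algebras, one of which is nuclear, with
$\B\cong\B\otimes\JS$.
\begin{enumerate}
\item Suppose that $\varphi$ is homotopic to a full homomorphism, and let $(Y,y_0)$ be a
connected finite CW complex with base point. Then $\alpha\mapsto\langle\alpha,\varphi\rangle$
is a bijection from the set of based homotopy classes of maps
$(Y,y_0)\to(\Hom(\A,\B),\varphi)$ onto $\KK(C_\A,SC_0(Y\setminus\{y_0\},\B))$.
For $Y=S^n$, $n\ge1$, it is a group isomorphism
$\pi_n(\Hom(\A,\B),\varphi)\cong\Exts^n(\A,\B)$.
\item Full homomorphisms $\varphi,\psi$ are homotopic if and only if
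$\langle\psi,\varphi\rangle=0$.
\item For full $\varphi,\psi$, there is a unitary $u\in\B$ such that $\psi$ is homotopic to
$\Ad u\circ\varphi$ if and only if $\varphi$ and $\psi$ have the same class in $\KK(\A,\B)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) Let $\theta$ be a full homomorphism homotopic to $\varphi$. By (F1), Theorem
\ref{thm:main} (ii) applies. The path component of $\Theta$ in $\sS(\theta)$ is an H-space,
so based and free homotopy classes of maps into it agree. By Proposition
\ref{prop:stable}, our set of homotopy classes is therefore identified with the kernel of
$\ev_{y_0}$ on $\K_1(\D_Y(\theta))$. The constant family $\theta$ is full over $C(Y,\B)$.
So Proposition \ref{prop:KK} identifies this kernel with the stated $\KK$-group.
The class of $\alpha$ goes to $\langle\alpha,\theta\rangle=\langle\alpha,\varphi\rangle$.

(ii) By (F1), $\varphi$ and $\psi$ are weakly equivalent. Since
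$\chi([\psi,\varphi]_\varphi)=\langle\psi,\varphi\rangle$, sufficiency follows from
Theorem \ref{thm:main} (iii). Necessity is clear.

(iii) Again only sufficiency needs a proof. If the $\KK$-classes agree, the diagram in
the proof of Proposition \ref{prop:KK} shows that $[\psi,\varphi]_\varphi$ lies in the image
of $\K_1(\B)$. By (Z3) and Lemma \ref{lem:index} (ii), it equals
$[\Ad u\circ\varphi,\varphi]_\varphi$ for a unitary $u\in\B$.
Then $\langle\psi,\Ad u\circ\varphi\rangle=0$, and (ii) applies.
\end{proof}

\subsection{Homotopy equivalences}
Schafhauser \cite{Sch} showed that, for the algebras in the next corollary, a unital
embedding which is invertible both in $\KK$-theory and on traces yields an isomorphism.
If the condition on traces is dropped, we obtain a Whitehead type theorem.

\begin{corollary}
Two separable unital simple nuclear $\JS$-stable $C^*$-algebras are homotopy equivalent
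if and only if there are unital embeddings in both directions with mutually inverse
$\KK$-classes.
\end{corollary}
\begin{proof}
For such embeddings, both compositions are homotopic to inner automorphisms by Theorem
\ref{thm:full} (iii). So each embedding has a left and a right homotopy inverse.
Conversely, a homotopy equivalence between unital $C^*$-algebras is unital, because
the only projection homotopic to $1$ is $1$.
\end{proof}

\begin{corollary}\label{cor:spaces}
Let $(X,x_0)$ and $(Y,y_0)$ be connected finite CW complexes with base points. Put
$I=C_0(X\setminus\{x_0\})$ and $J=C_0(Y\setminus\{y_0\})$.
\begin{enumerate}
\item The canonical map from the set of homotopy classes of $*$-homomorphisms
$I\to J\otimes\JS$ to $\KK(I,J\otimes\JS)\cong\KK(I,J)$ is bijective.
\item $I\otimes\JS$ and $J\otimes\JS$ are homotopy equivalent if and only if
$\K^i(X)\cong\K^i(Y)$ for $i=0,1$. In particular, $C_0(\R^n)\otimes\JS$ is homotopy
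equivalent to $C_0(\R^{n+2})\otimes\JS$ for $n\ge1$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) The $*$-homomorphisms $I\to J\otimes\JS$ are the based maps from $Y$ to
$(\Hom(C(X),\JS),\ev_{x_0})$. Let $\gamma:[0,1]\to X$ be a continuous surjection with
$\gamma(0)=x_0$. Then $f\mapsto j(f\circ\gamma)$ is full and homotopic to $\ev_{x_0}$,
so Theorem \ref{thm:full} (i) applies. The ideal $SI$ of $C_{C(X)}$ has the contractible
quotient $C_0(0,1]$. Hence restriction gives
$\KK(C_{C(X)},SJ\otimes\JS)\cong\KK(I,J\otimes\JS)$, and it sends
$\langle\alpha,\ev_{x_0}\rangle$ to the class of $\alpha|_I$.

(ii) Necessity is clear. If the $\K$-groups are isomorphic, then $I$ and $J$ are
$\KK$-equivalent by the UCT \cite{RS}. By (i), there are $f:I\to J\otimes\JS$ and
$g:J\to I\otimes\JS$ which represent mutually inverse classes. Fix an isomorphism
$\nu:\JS\otimes\JS\to\JS$, and write $f^\sharp=(\id\otimes\nu)\circ(f\otimes\id_\JS)$.
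By (Z1), the maps $\nu\circ(\id\otimes\nu)$ and $\nu\circ(\nu\otimes\id)$ are homotopic.
So $g^\sharp f^\sharp$ is homotopic to $(g^\sharp f)^\sharp$. By (i), $g^\sharp f$ is
homotopic to $\id_I\otimes1$, and by (Z1), $(\id_I\otimes1)^\sharp$ is homotopic to the
identity. The same argument applies to $f^\sharp g^\sharp$.
\end{proof}

\section{Examples}
In this section $\B$ is a separable unital $\JS$-stable $C^*$-algebra and $n\ge1$.

\medskip\noindent
{\bf 1.} Cuntz--Krieger algebras:
Let $A$ be an irreducible non permutation $N\times N$ matrix with entries in $\{0,1\}$.
Let $R_1$ be the matrix whose first row consists of ones and whose other rows vanish, and
put $\widehat A=A+R_1-AR_1$. By \cite[Lemma 2.1]{MS},
\[
G_1:=\Exts^1(\mathcal{O}_A,\bbC)=\Z^N/(1-\widehat A)\Z^N,
\]
and $G_0:=\Exts^0(\mathcal{O}_A,\bbC)$ is the free abelian group of the vectors in
$\operatorname{Ker}(1-A)$ with coordinate sum zero. For every unital embedding
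$\varphi:\mathcal{O}_A\to\B$, Theorem \ref{thm:full} and the K\"unneth theorem \cite{RS}
give an exact sequence
\begin{multline*}
0\to(G_1\otimes\K_{n+1}(\B))\oplus(G_0\otimes\K_n(\B))\\
\to\pi_n(\Hom(\mathcal{O}_A,\B),\varphi)\to\operatorname{Tor}_1^\Z(G_1,\K_n(\B))\to0 .
\end{multline*}
For $\B=\mathcal{O}_A$ these are the groups computed in \cite{MS}.

\medskip\noindent
{\bf 2.} Commuting unitaries:
The space of $k$-tuples of commuting unitaries in $\B$ is $\Hom(C(\T^k),\B)$.
As in the proof of Corollary \ref{cor:spaces}, the tuple $(1,\dots,1)$ is homotopic to a
full homomorphism. At this base point, we therefore have
\[
\pi_n(\Hom(C(\T^k),\B))\cong\bigoplus_{i=1}^k\K_{n+i}(\B)^{\binom ki}.
\]
The case $k=1$ is Jiang's formula. For $\B=\JS$ and $k=3$, the groups are $\Z^4$ for odd
$n$ and $\Z^3$ for even $n$.

\medskip\noindent
{\bf 3.} Rotation algebras:
Let $\A$ be an irrational rotation algebra. Then $\K_0(C_\A)\cong\Z^2$ and
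$\K_1(C_\A)\cong\Z$. So for every $\varphi\in\Hom(\A,\B)$ we have
\[
\pi_n(\Hom(\A,\B),\varphi)\cong\K_{n+1}(\B)^2\oplus\K_n(\B).
\]
The answer does not depend on the angle, and it agrees with that for commuting pairs.

\medskip\noindent
{\bf 4.} Representation spaces:
For any countable group $\Gamma$, the space of homomorphisms from $\Gamma$ to the unitary
group of $\B$ is $\Hom(C^*(\Gamma),\B)$. By Theorem \ref{thm:A}, all of its path components
have $2$-periodic homotopy groups. Some assumption on $\B$ is needed even for $\Gamma=\Z$,
since the unitary group of $M_2$ has $\pi_2=0$ and $\pi_4\cong\Z/2\Z$.

\end{document}
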